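\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\Alg}{\mathtt{Alg}}
\newcommand{\Man}{\mathtt{Man}}
\newcommand{\col}{\searrow_1}
\DeclareMathOperator{\lk}{lk}

\title{A group-theoretic framework for manifolds and links of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blackwell, Kirby, Klug, Longo, and Ruppik described links in $3$-manifolds and knotted surfaces in $4$-manifolds by pairs and triples of surjections from a punctured surface group to a free group, and asked whether such a description exists above dimension four. We show that it exists in every dimension. Closed, connected, oriented PL $n$-manifolds with a codimension-two link correspond bijectively to suitable $(n-1)$-tuples of surjections modulo four algebraic moves, and the same holds smoothly for $n\le 6$. The main step is a Reidemeister--Singer theorem in all dimensions: two PL multisections of a compact orientable manifold that agree on the boundary become isotopic after stabilization.
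\end{abstract}

\maketitle

\section{Introduction}

Unless we say otherwise, manifolds and maps are piecewise linear (PL) and submanifolds are locally flat. A \emph{link} in a closed $n$-manifold is a closed submanifold of dimension $n-2$, which may be empty, disconnected, or non-orientable.

A Heegaard splitting is recorded by two surjections from a surface group to a free group. This viewpoint goes back to Stallings and Jaco \cite{Sta66,Jac69}, and together with the Reidemeister--Singer theorem it turns the classification of closed oriented $3$-manifolds into a problem about such pairs. Abrams, Gay, and Kirby \cite{AGK18} did the same for $4$-manifolds, using triples of surjections and the trisections of \cite{GK16}. By puncturing the surface and using bridge trisections \cite{MZ18,HKM20}, Blackwell, Kirby, Klug, Longo, and Ruppik extended both correspondences to links \cite[Thms.~3.2 and~4.8]{BKKLR23}. Their paper ends by asking whether there are such bijections for $n>4$.

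The natural decompositions to use are the \emph{multisections} of Ben Aribi, Courte, Golla, and Moussard \cite{BCGM23}. These cut an $n$-manifold into $n-1$ sectors, so that all the sectors meet in a surface and every other intersection is a $1$-handlebody. Those authors showed that the diagram of a multisection determines the PL manifold, and proved existence in dimension five. Bridge position for $3$-manifolds in $S^5$ was established in \cite{ABKNP26}. Recently Courte, Moussard, Ren, and Zhou proved that multisections and bridge positions exist in all dimensions \cite{CMRZ26}. A bijection also requires a uniqueness theorem. Whether multisections are unique up to stabilization was asked in \cite{BCGM23}, and to our knowledge it has remained open in every dimension $n\ge5$.

We prove this uniqueness in the PL category, for all $n$ and relative to an arbitrary decomposition of the boundary (Theorem~\ref{thm:unique}). The relative form gives a uniqueness theorem for bridge multisections of links (Theorem~\ref{thm:bridge}). From it we obtain our main result (Theorem~\ref{thm:main}), a bijection for every $n\ge 3$:
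\[
\frac{\{\phi_1,\dots,\phi_{n-1}\colon \pi_1(\Sigma_g-\{2b\text{ pts}\})\twoheadrightarrow F_{g+b}\}}{\text{four algebraic moves}}
\ \xrightarrow{\ \cong\ }\
\frac{\{\text{links in closed connected oriented $n$-manifolds}\}}{\text{orientation-preserving PL homeomorphism}}.
\]
The $\phi_i$ are bounding homomorphisms in the sense of \cite{BKKLR23}, and each proper subtuple must be equivalent to a constant one. For $b=0$ we get the closed manifolds themselves, and the only moves are automorphisms and stabilization. For $n\le6$ the right side may be read smoothly. For $n=7$ a tuple no longer determines the smooth structure.

The proof of uniqueness is an induction on dimension. Given any decomposition into $n-1$ regions, we can repair the intersection of two regions by inserting a multisection of that intersection. By induction the repair is well defined up to stabilization, and the key point is that different repairs commute. Their product is therefore an invariant of the decomposition. We show that it is unchanged by Pachner moves between vertex-colored triangulations with no monochromatic interior triangle. Such triangulations are connected by such moves once $2(n-1)\ge n+2$, that is, once $n\ge4$. Thus the only uniqueness theorem for multisections that we assume is the classical one in dimension three.

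Several ingredients are borrowed. Decompositions dual to colored triangulations were used in \cite{RT20}, and Pachner moves on them in dimension four in \cite{BHRT18}. Our method of coloring a sequence of Pachner moves adapts that of Izmestiev, Klee, and Novik \cite{IKN17}. Our patches are a variant of the modification used to prove existence in \cite[Sec.~3]{CMRZ26}.

Section~\ref{sec:colorings} contains the combinatorial preparation and Section~\ref{sec:unique} proves uniqueness. Section~\ref{sec:links} treats links and carries out the translation into algebra. Section~\ref{sec:consequences} gives an example and the smooth consequences.

\section{Colored manifolds from triangulations}\label{sec:colorings}

Manifolds in this section are compact. Isotopies are ambient, and fix the boundary unless we say otherwise. By the Alexander trick, two decompositions of a ball that are homeomorphic rel boundary are isotopic.

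\subsection{Colorings}

For a finite nonempty set $I$ let $\V^I=\R^I/\R(1,\dots,1)$, and say that $x\in\V^I$ has color $i$ if $x_i$ is a largest coordinate. Put $|x|=\max_i x_i-\min_i x_i$ and $D^I=\{|x|\le1\}$. A subscript $J$ on a colored space denotes the set of points having all the colors in $J$. If $\emptyset\ne J\subsetneq I$, then $D^I_J$ is the cone on the ball $(\partial D^I)_J$. For a partition $I=A\sqcup B$ there is a homeomorphism
\begin{equation}\label{eq:split}
\V^I\cong \V^A\times\V^B\times\R,\qquad x\mapsto (x|_A,\ x|_B,\ t),\quad t=\max\nolimits_A x-\max\nolimits_B x.
\end{equation}
Colors are read from the first factor where $t\ge0$ and from the second where $t\le0$.

\begin{definition}[Coloring]
A \emph{$C$-coloring} $M$ of an $n$-manifold $Z$ is a cover by closed subpolyhedra $Z_i$, $i\in C$, called \emph{regions}, which near a point with set of colors $I$ is modeled on $\R^{n+1-|I|}\times\V^I$. At boundary points the first factor is a half-space. The manifolds $M_I=Z_I=\bigcap_{i\in I}Z_i$, for $I\neq\emptyset$, are the \emph{pieces}. They may be empty or disconnected. We write $\partial_-Z_I=Z_I\cap\partial Z$ and $\partial_+Z_I=\bigcup_{j\notin I}Z_{I\cup j}$.
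\end{definition}

We take all collars and regular neighborhoods to be compatible with the pieces. They exist and are unique by the usual arguments \cite[Chs.~2--4]{RS72}. Iterating collars and \eqref{eq:split} gives $Z_A$ a product neighborhood $Z_A\times D^A$ in $\bigcup_{a\in A}Z_a$. On it the colors in $A$ are read from $D^A$ and the other colors from $\partial_+Z_A$. By \eqref{eq:split}, merging several colors into one gives a coloring. So does gluing two manifolds with disjoint sets of colors along a wall on which their colorings are transverse.

A \emph{colored triangulation} $T$ has a color $c(v)\in C$ at each vertex; adjacent vertices may have the same color. Let $T[i]$ be the full subcomplex on the vertices of color $i$, and let $f_i$ be the sum of their barycentric coordinates. The \emph{dual coloring} $M(T)$ has regions $\{f_i\ge f_j\text{ for all }j\}$. Take a derived subdivision whose vertices map to barycenters under $(f_i)$. Then the $i$th region is the union of the cells dual to the vertices of color $i$. Hence $M(T)$ is a coloring, obtained by merging colors in the dual cell decomposition, and its $i$th region is a regular neighborhood of $T[i]$.

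For polyhedra $K_0\subset K$ write $K\col K_0$ if $K$ collapses to the union of $K_0$ and a polyhedron of dimension at most one. This relation is transitive. A piece is \emph{good} if $Z_I\col\partial_-Z_I$. Equivalently, it is built from a collar on $\partial_-Z_I$ with $0$- and $1$-handles.

\begin{lemma}[Colorings to triangulations]\label{lem:triangulate}
Let $M,M'$ be colorings of $Z$ that agree on $\partial Z$. There are colored triangulations $T,T'$ that agree on $\partial Z$, and isotopies carrying $M$ to $M(T)$ and $M'$ to $M(T')$ that move $\partial Z$ in the same way. If all regions of $M$ and $M'$ are good, we can arrange that each $T[i]$ and $T'[i]$ collapses simplicially to the union of a graph and its part in $\partial Z$.
\end{lemma}

\begin{proof}
Order the colors. Take the second derived subdivision of a triangulation in which all pieces of $M$ and $M'$ are subcomplexes. Define $T$ by giving each vertex its least color in $M$, and define $T'$ likewise. Then $Z_1\cup\dots\cup Z_k=\{f_j=0\text{ for }j>k\}$. Also $T[k]$ is $Z_k$ minus an open regular neighborhood of the earlier regions, so $(T[k],T[k]\cap\partial Z)\cong(Z_k,\partial_-Z_k)$.

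Suppose the regions of color less than $k$ have been expanded to their positions in $M(T)$. In the closure of their complement, what remains of $Z_k$ is $\{f_j=0\text{ for }j>k\}$, and the $k$th region of $M(T)$ is $\{f_j\le f_k\text{ for }j>k\}$. The latter is a regular neighborhood of the former, compatible with all pieces. So we reach it by pushing the frontier of $Z_k$ along a collar. The collars and the isotopies between regular neighborhoods can be chosen on $\partial Z$ first, and we use the same choices there for $M'$.

If the regions are good, glue $T[i]$ to $T'[i]$ along their common part in $\partial Z$. The union collapses to that part together with a graph, and does so simplicially after subdivision \cite[Ch.~II]{Hud69}. Every simplex is the join of its monochromatic faces, so these subdivisions extend to $T$ and $T'$ without changing the $f_i$.
\end{proof}

If $u$ is a vertex of a complex $\Lambda$, we write $\Lambda-u$ for the subcomplex of simplices not containing $u$.

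\begin{lemma}[Contraction]\label{lem:contract}
Let $u$ be a vertex of a colored triangulated sphere $\Lambda$, and let $v$ be a new vertex of the same color. The balls $v*\Lambda$ and $u*(\Lambda-u)$ have isotopic dual colorings.
\end{lemma}

\begin{proof}
In the dual of $v*\Lambda$, merge the cells dual to $u*\rho$ and $v*\rho$ for each $\rho\in\lk_\Lambda(u)$, including $\rho=\emptyset$. These two balls meet in the common facet dual to $uv*\rho$, so their union is a ball. The coloring is unchanged, and the new decomposition into balls has the same incidences as the dual of $u*(\Lambda-u)$. Coning cell by cell gives a homeomorphism rel boundary.
\end{proof}

\subsection{Flips}

A \emph{flip}, or Pachner move, in an $m$-manifold replaces $\sigma*\partial\tau$ by $\partial\sigma*\tau$. Here $\sigma$ and $\tau$ have $m+2$ vertices in all, and $\tau$ is not already a simplex. We identify simplices with their vertex sets. For $\kappa=1$, the next two lemmas are essentially \cite[Thms.~3.1 and~1.1]{IKN17}, apart from the control of the boundary and of the isotopy class.

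\begin{lemma}[Extending colors]\label{lem:extend}
Let $\Omega$ be a finite complex whose simplices have at most $\kappa r$ vertices, and let $\Omega_0$ be a subcomplex colored by $\{1,\dots,r\}$. After starring some simplices outside $\Omega_0$, we can make $\Omega_0$ full and extend the colors so that every monochromatic simplex with more than $\kappa$ vertices lies in $\Omega_0$.
\end{lemma}

\begin{proof}
Make $\Omega_0$ full and give all other vertices the color $1$. We treat $j=r,r-1,\dots,2$ in turn. Assume that simplices outside $\Omega_0$ with all colors at most $j$ have at most $\kappa j$ vertices, as holds for $j=r$. In order of decreasing dimension, star all simplices outside $\Omega_0$ that have all colors less than $j$ and more than $\kappa(j-1)$ vertices. Give the new vertices the color $j$. The assumption now holds for $j-1$.

A new monochromatic simplex consists of the barycenters of a chain $\omega_1\subsetneq\dots\subsetneq\omega_s$ of starred simplices, together with $s'$ old vertices of color $j$ that span a simplex with $\omega_s$. Thus $\kappa(j-1)+s+s'\le|\omega_s|+s'\le\kappa j$, so $s+s'\le\kappa$. Finally, the assumption for $j=1$ takes care of the color $1$.
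\end{proof}

Call a colored triangulation \emph{$\kappa$-thin} if every monochromatic simplex with more than $\kappa$ vertices lies in the boundary.

\begin{lemma}[Colored flips]\label{lem:sweep}
Let $T,T'$ be $\kappa$-thin triangulations of an $m$-manifold $Z$, colored by $\{1,\dots,r\}$, which agree on $\partial Z$. If $\kappa r\ge m+2$, then $T$ is carried to $T'$ by color-preserving flips through $\kappa$-thin triangulations, followed by an isotopy.
\end{lemma}

\begin{proof}
In any sequence of flips, give each newly created vertex a new name. Let $\Omega$ be the union of all the triangulations in the sequence and all the simplices $\sigma\cup\tau$. Let $\Omega_0$ be the union of the first and last triangulations.

\smallskip
\textbf{First stage (Subdividing flips):}
Starring $\Omega$ at a simplex $\omega\notin\Omega_0$, with new vertex $v$, gives another sequence of flips with the same ends. To see this, consider a flip with $\omega\subset\sigma\cup\tau$; the others are unaffected. List the vertices $x_1,x_2,\dots$ of $\omega$ with those in $\tau$ first. Replace the flip by the successive flips $(\sigma_k,\tau_k)$, where
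\begin{equation}\label{eq:subflip}
\sigma_k=(\sigma-\omega)\cup\{x_j:j>k\},\qquad \tau_k=(\tau-\omega)\cup\{x_j:j<k\},
\end{equation}
and $v$ is added to $\tau_k$ if $x_k\in\tau$ and to $\sigma_k$ if $x_k\in\sigma$. Each facet of $\sigma_k*\partial\tau_k$ either lies in the starred $\sigma*\partial\tau$ or was created by an earlier one of these flips. The simplex $\tau_k$ is not yet present: it contains the vertices omitted from the earlier flips, and it does not lie in the starred triangulation because $\tau$ was absent. So the flips are legal, and they end at the starred $\partial\sigma*\tau$.

\smallskip
\textbf{Second stage (Ignoring colors):}
By Casali's relative form of Pachner's theorem \cite{Cas95}, any triangulated ball is related by flips to the cone on its boundary. So two balls with the same boundary are related by flips. By the first stage we may take $\Omega_0$ full, and then these flips remain legal inside a larger triangulation. It therefore suffices to connect $T$ to $T'$ by retriangulating one ball at a time, rel its boundary.

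Replace the stars of the boundary vertices, one after another, by cones on their boundaries. This inserts the same triangulated collar into $T$ and $T'$. After an isotopy they agree on this collar, so they have a common subdivision $T''$ that does not subdivide $\partial Z$. To pass from $T$ to $T''$, first star all interior simplices in order of decreasing dimension. Then, in order of increasing dimension, replace the cone structure on each interior simplex by the restriction of $T''$, and join with the boundary of the dual cell. Each step retriangulates a ball. The same applies to $T'$.

We can also exchange an interior vertex $v$ for a new one. Star a facet containing $v$ with a vertex $w$, and then replace the star $v*\Lambda$ of $v$ by $w*(\Lambda-w)$. Doing this first for every interior vertex, we arrange that the two ends of the sequence share only their boundary.

\smallskip
\textbf{Third stage (Restoring colors):}
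The colors of $T$ and $T'$ now define a coloring of $\Omega_0$. Apply Lemma~\ref{lem:extend} and the first stage.
\end{proof}

\section{Uniqueness of multisections}\label{sec:unique}

From now on $n\ge3$ and $C=\{1,\dots,n-1\}$. In a $C$-colored $n$-manifold, the piece $\Sigma=Z_C$ is a surface.

\begin{definition}[Multisection \cite{BCGM23,CMRZ26}]
A \emph{multisection} of a compact $n$-manifold is a $C$-coloring in which every piece $Z_I$ with $I\ne C$ is good.
\end{definition}

If the manifold is closed and connected, then so is $\Sigma$, and the other pieces are connected $1$-handlebodies \cite[Sec.~2.1]{CMRZ26}. The relative multisections of \cite{Dis26} are a special case of the definition.

The genus one multisections of $S^n$ correspond to the partitions $C=P\sqcup Q$ into nonempty sets. The solid torus $Z_{C-i}$ has one meridian for all $i\in P$, and a dual meridian for all $i\in Q$ \cite[Sec.~4.2]{BCGM23}. A \emph{stabilization} of a $C$-coloring is a connected sum with one of these, performed in a standard ball $D^2\times D^C$ around an interior point of $\Sigma$. It keeps good pieces good. Two colorings are \emph{stably isotopic} if they become isotopic after stabilizations. This is an equivalence relation, because two stabilizations can be shrunk into disjoint balls. We write $[M]$ for the class of $M$.

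\begin{theorem}[Stable uniqueness]\label{thm:unique}
Let $Z$ be a compact orientable $n$-manifold, $n\geq3$. Every $C$-coloring of $\partial Z$ extends to a multisection of $Z$, and any two such extensions are stably isotopic rel $\partial Z$.
\end{theorem}

Existence for closed manifolds is due to \cite{CMRZ26}. We include existence with prescribed boundary because the induction uses it.

\subsection{Patches}

Let $M$ be a $C$-coloring of $Z$, let $C=A\sqcup B$ with $A,B$ nonempty, and put $Y=Z_A$. Then $\partial_+Y$ is colored by $B$. A \emph{foot} is a compact codimension-zero submanifold $U\subset\partial_+Y-\partial Z$ whose boundary is transverse to this coloring. Let $U^c$ be the closure of $\partial_+Y-U$. Let $\beta_U$ be the coloring of $\partial Y$ that is the given one on $U$ and has a new color $\star$ elsewhere.

\begin{definition}[Patch]
Let $N$ be a $(B\cup\star)$-coloring of $Y$ extending some $\beta_U$. Its \emph{support} is $W=\bigcup_{j\in B}N_j$. The \emph{overlay} $M^N$ is obtained from $M$ by recoloring $W\times D^A\subset Y\times D^A$ with the colors in $B$ given by $N$. We call $N$ an \emph{$A$-patch} if $N_J$ is good for all nonempty $J\subset B$.
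\end{definition}

The overlay is a coloring by \eqref{eq:split}, and its isotopy class depends only on that of $N$. A foot is \emph{full} if $U^c$ is a collar of the boundary of $\partial_+Y$. Any patch can be given a full foot by adding to its support a collar of $\partial_+M^N_A$, cut off near $\partial Z$. This changes $M^N$ by an isotopy. The following computation parallels \cite[Sec.~3.3]{CMRZ26}.

\begin{lemma}[Pieces of an overlay]\label{lem:pieces}
Let $N$ be an $A$-patch, let $\emptyset\neq I\subset C$, and put $J=I\cap B$.
\begin{enumerate}
\item If $A\not\subset I$, then $M^N_I$ is obtained from $Z_I$ by attaching $0$- and $1$-handles, up to homeomorphism rel $\partial_-Z_I$. In particular it is good if $Z_I$ is.
\item If $A\subset I$, then $M^N_I=N_{J\cup\star}\cup U^c_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A'=I\cap A$. If $A'=\emptyset$, we have attached $N_J\times D^A$ along $U_J\times D^A$. Suppose $\emptyset\ne A'\ne A$, so that $D^A_{A'}$ is the cone on a ball. If $J=\emptyset$, we have only removed the collar $W\times D^A_{A'}$. If $J\ne\emptyset$, we have removed the collar $U_J\times D^A_{A'}$, attached $N_J\times(\partial D^A)_{A'}$ along $U_J\times(\partial D^A)_{A'}$, and added the collar $N_{J\cup\star}\times D^A_{A'}$. Since $N_J\col U_J$, this proves (1). If $A'=A$, the piece lies in $Y\times0$, and (2) is immediate.
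\end{proof}

\begin{lemma}[Absorbing patches]\label{lem:absorb}
In each of the following cases the result is isotopic to $M^{N''}$ for a single $A$-patch $N''$:
\begin{enumerate}
\item we apply two $A$-patches to $M$ in succession;
\item we apply an $E$-patch $N$ to $M$, where $A\subsetneq E\subsetneq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), give the second patch a full foot and take the union of the two colored supports. Its pieces are good by transitivity of $\col$.

For (2), put $J=E-A$ and let $\gamma$ be the coloring of $\partial_+Y$. Since $\gamma_J=Z_E$, we can form the overlay $\gamma'=\gamma^N$ inside $\partial_+Y$. By \eqref{eq:split}, $\partial_+Y$ has a neighborhood $\partial_+Y\times\V^A\times\R$ in $Z$, with coordinates $(y,x,t)$. There $M$ is read from $\gamma$ where $t\le0$ and from $x$ where $t\ge0$. We describe colorings of this neighborhood by partitions of the half-plane with coordinates $(t,|x|)$.

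After shrinking the recolored set along a collar in the $t$ direction, $M^N$ is obtained by using $\gamma'$ in place of $\gamma$ over the square $[-1,0]\times[0,1]$. A compactly supported isotopy of the half-plane carries this square to $[1,2]\times[0,1]$, and carries the $\gamma$ part to $\{t\le0\}\cup[0,1]^2$. It lifts to an isotopy of $\V^A\times\R$ that preserves the colors of $x$. We cut it off near $\partial Z$, where $\gamma=\gamma'$. The result is $M^{N''}$, where away from $\partial Z$ the coloring $N''$ is $\gamma$ on $\partial_+Y\times[0,1]$, is $\gamma'$ on $\partial_+Y\times[1,2]$, and is $\star$ elsewhere.

It remains to check that $N''_I$ is good for $\emptyset\ne I\subset B$. If $I\subset J$, it collapses vertically to $\gamma_I\times0$. Otherwise it collapses vertically to the union of $\gamma_I\times[0,1]$ and $N_{I-J}\times D^J_{I\cap J}\times\{1\}$. It is then good because $N_{I-J}$ is.
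\end{proof}

\subsection{Resolutions}

In this subsection $Z$ is orientable, $n\ge4$, and we assume Theorem~\ref{thm:unique} in dimensions less than $n$. Let $A\subsetneq C$ with $|A|\ge2$. Then $Y=Z_A$ is orientable of dimension $d=|B|+2$, where $3\le d<n$, and $B\cup\star$ has $d-1$ elements. So the theorem applies to $Y$. We call $M$ \emph{$A$-resolved} if $Z_I$ is good whenever $A\subset I\subsetneq C$. An $A$-patch $N$ is \emph{resolving} if $M^N$ is $A$-resolved.

\begin{lemma}[Existence of resolutions]\label{lem:avoid}
Let $K\subset\partial_+Y$ be a compact subpolyhedron such that $K\cap Z_I\col K\cap\partial_-Z_I$ whenever $A\subset I\subsetneq C$. There is a resolving $A$-patch whose support misses $K$.
\end{lemma}

\begin{proof}
Let $U^c$ be a regular neighborhood of $K\cup\partial(\partial_+Y)$ in $\partial_+Y$, and let $N$ be a multisection of $Y$ extending $\beta_U$. For $I=A\cup J\ne C$, Lemma~\ref{lem:pieces}(2) gives
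\[
M^N_I\ \col\ \partial_-Z_I\cup U^c_J\ \searrow\ \partial_-Z_I\cup(K\cap Z_I)\ \col\ \partial_-Z_I.\qedhere
\]
\end{proof}

\begin{lemma}[Uniqueness of resolutions]\label{lem:resolve}
The class $R_A[M]=[M^N]$, for a resolving $A$-patch $N$, depends only on $[M]$. It equals $[M]$ if $M$ is $A$-resolved. It is unchanged if we first apply to $M$ an $E$-patch with $E\supset A$.
\end{lemma}

\begin{proof}
Give two resolving patches the same full foot. By Lemma~\ref{lem:pieces}(2) they are multisections of $Y$, so they are stably isotopic. We must check that stabilizing $N$ stabilizes $M^N$.

Near a point of the central surface of $N$, write $Y$ as $\R^2\times\V^B\times\R$, with $t\ge0$ colored $\star$. In the product of this chart with $\V^A$, the colors in $B$ occupy $\{t\le0,\ |x|\le1\}$. Straightening this set to $\{t\le0\}$ identifies $M^N$ there with $\R^2\times\V^C$. So stabilizing $N$ changes $M^N$ inside a standard ball, by connected sum with a colored sphere. To describe that sphere, color $S^n=\partial(D^{d+1}\times D^A)$ from the second factor. Its piece indexed by $A$ is $S^d$, and its other nonempty pieces are balls. The summand is the overlay by the genus one multisection of $S^d$ used to stabilize $N$. By Lemma~\ref{lem:pieces}, this is a genus one multisection of $S^n$.

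Thus $[M^N]$ is independent of $N$. Suppose next that $M'$ is a stabilization of $M$ at a point $z$. Choose $N$ with support missing $z$, by Lemma~\ref{lem:avoid}, and shrink the stabilization away from the support. Then $N$ is also a patch for $M'$. The coloring $(M')^N$ is a stabilization of $M^N$, and so it is $A$-resolved and has the same class.

The second assertion follows by using the empty patch, and the third follows from Lemma~\ref{lem:absorb}.
\end{proof}

\begin{lemma}[Resolutions commute]\label{lem:commute}
If $A\ne A'$ have two elements each, then $R_AR_{A'}=R_{A'}R_A$.
\end{lemma}

\begin{proof}
Put $E=A\cup A'$. If $E=C$, regard every coloring as $E$-resolved and $R_E$ as the identity. Since $R_AR_E=R_A$ and $R_{A'}R_E=R_{A'}$, we may assume that $M$ is $E$-resolved.

Choose two disjoint finite sets in the interior of $\Sigma$, each meeting every component. Let $O,O'$ be small disjoint open regular neighborhoods of them in $Z$. Then $K=Z_E-O$ satisfies the hypothesis of Lemma~\ref{lem:avoid}. Indeed, $K\cap Z_I$ is either a good piece with some half-balls removed, or it is $\Sigma-O$, which collapses from its new boundary circles to the union of $\partial\Sigma$ and a graph. So there is a resolving $A$-patch $N$ whose support meets $Z_E$ only in $O$. Likewise there is a resolving $A'$-patch $N'$ whose support meets $Z_E$ only in $O'$.

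Since $Z_A\cap Z_{A'}=Z_E$, the supports are disjoint. Using thin product neighborhoods, we can apply both patches, in either order, to get a coloring $M^1$. Apply a resolving $E$-patch to $M^1$ to get $M^2$, taking $M^2=M^1$ if $E=C$. We claim that $M^2$ is $A'$-resolved. Let $A'\subset I\subsetneq C$. If $E\subset I$, the piece is good by construction. Otherwise $A\not\subset I$, and the piece is good in $M^{N'}$ and stays good by Lemma~\ref{lem:pieces}(1). Lemma~\ref{lem:resolve} now gives
\[
R_{A'}R_A[M]=R_{A'}[M^N]=R_{A'}[M^1]=R_{A'}[M^2]=[M^2].
\]
By symmetry, $R_AR_{A'}[M]=[M^2]$ as well.
\end{proof}

Let $\approx$ be the equivalence relation on colorings generated by isotopy and by applying $E$-patches with $|E|\ge2$. It is local: an equivalence inside a codimension-zero submanifold is an equivalence in $Z$.

\begin{corollary}\label{cor:invariant}
If $M\approx M'$ and both are multisections, then they are stably isotopic. Every coloring whose regions are good is equivalent to a multisection.
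\end{corollary}

\begin{proof}
Let $R$ be the product of the commuting operators $R_A$ with $|A|=2$. It fixes the class of a multisection. An $E$-patch does not change $R[M]$, since we may first apply an $R_A$ with $A\subset E$. This proves the first statement. For the second, apply resolving $A$-patches for all two-element sets $A$ in turn. By Lemma~\ref{lem:pieces}(1), a piece with $I\neq C$ that is good at one step remains good.
\end{proof}

\subsection{Proof of stable uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
We may assume that $Z$ is connected. For $n=3$ and $Z$ closed, the statement is the existence of Heegaard splittings together with the Reidemeister--Singer theorem. If $\partial Z\ne\emptyset$ and both colors occur on every boundary component, it is the sutured version of these results \cite[Sec.~2]{JTZ21}. If a boundary component has only one color, drill a vertical arc from it to $\Sigma$ and give a neighborhood of the arc the other color. This recolors a disk in the boundary, and it is undone by adding an exterior collar of the original color. Both existence and uniqueness thus reduce to the sutured case.

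Now let $n\ge4$ and assume the theorem in lower dimensions. \emph{Thin} will mean $2$-thin.

\smallskip
\textbf{First stage (Flips):}
We claim that a flip $\sigma*\partial\tau\to\partial\sigma*\tau$ changes the dual coloring by $\approx$, provided that neither $\sigma$ nor $\tau$ is monochromatic with three or more vertices. Put $A=c(\sigma)$ and $J=c(\tau)$.

If $A$ and $J$ share a color, Lemma~\ref{lem:contract} shows that both sides are isotopic to the cone on $\partial\sigma*\partial\tau$ from a vertex of that color. So assume that $A\cap J=\emptyset$, and put $q=|\sigma|-|A|$ and $p=|\tau|-|J|$.

For the moment regard each vertex as its own color. Give $D^\sigma\times D^\tau$ an exterior collar, colored from the first factor over $\partial D^\sigma\times D^\tau$ and from the second over $D^\sigma\times\partial D^\tau$. Coloring $D^\sigma\times D^\tau$ itself from the first factor gives a decomposition into balls with the same incidences as the dual of $\sigma*\partial\tau$. Coloring it from the second factor gives the dual of $\partial\sigma*\tau$. After merging colors we have $D^\sigma\cong D^A\times D^q$ and $D^\tau\cong D^p\times D^J$. So the flip is an overlay in $Z_A$, with support $D^q\times D^p\times D^J$ and foot $D^q\times\partial(D^p\times D^J)$. The piece of the support indexed by $J$ is a $p$-handle, and those indexed by proper subsets of $J$ are collars on the foot.

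This proves the claim if $|A|\ge2$ and $p\le1$, and symmetrically if $|J|\ge2$ and $q\le1$. If $\tau$ is monochromatic, then $|\tau|\le2$ and $|\sigma|\ge4$, so we are in the first case. Likewise, if $\sigma$ is monochromatic we are in the second.

There remains the case $|A|,|J|,p,q\ge2$, which we treat by downward induction on the number of colors in $\sigma\cup\tau$. Here $|A\cup J|=n+2-p-q\le n-2$, so some color is unused. Give it to a new vertex $v$, and subdivide the flip by \eqref{eq:subflip} with $\omega=\sigma\cup\tau$. Order the vertices so that the first $|J|$ have distinct colors and so do the last $|A|$. For $x_k\in\tau$ we have $\sigma_k\supset\sigma$ and $\tau_k=\{v,x_1,\dots,x_{k-1}\}$, so this flip satisfies the hypothesis of the claim. If $k\le|J|$, the colors of $\tau_k$ are distinct, and the flip is one already treated. If $k>|J|$, the omitted vertex $x_k$ repeats a color, so the flip has more colors than before and the induction applies. The flips with $x_k\in\sigma$ are symmetric. This proves the claim.

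Since $2(n-1)\ge n+2$, Lemma~\ref{lem:sweep} now shows that \emph{any two thin triangulations of an orientable $n$-manifold that agree on its boundary have equivalent dual colorings}.

\smallskip
\textbf{Second stage (Thinning):}
Suppose that each $T[i]$ collapses simplicially to the union of a graph and its part in $\partial Z$. We claim that $M(T)\approx M(T^*)$ for a thin $T^*$ with the same boundary. Order the collapses by decreasing dimension, and ignore those that remove a vertex and an edge. It suffices to carry out one remaining collapse, of a simplex $\tau*u\in T[i]$ from its free face $\tau$, without otherwise changing the monochromatic simplices with three or more vertices.

The simplex $\tau$ is interior and $|\tau|\ge2$. Its link $L$ is a sphere in which $u$ is the only vertex of color $i$. The ball $\Delta=\tau*(L-u)$ has no monochromatic interior simplex. Apply Lemma~\ref{lem:extend} to the cone on $\partial\Delta$, obtaining a thin ball in which $\partial\Delta$ is full, and substitute it for $\Delta$. By the first stage this is an equivalence, and it does not affect the monochromatic simplices with three or more vertices. We may therefore assume that every simplex of $L-u$ outside $\lk_L(u)$ has a vertex that is not adjacent to $u$ in $T$.

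It follows that we can replace $\tau*L$ by $u*\partial\tau*(L-u)$ and still have a simplicial complex. Put $\Lambda=\partial\tau*L$. These two balls are $s*(\Lambda-s)$, for any vertex $s\in\tau$, and $u*(\Lambda-u)$. By Lemma~\ref{lem:contract} the replacement is an isotopy of the dual coloring. Among monochromatic simplices it removes exactly $\tau$ and $\tau*u$, and it creates none. This proves the claim.

\smallskip
\textbf{Third stage (Conclusion):}
Let $M,M'$ be multisections that agree on $\partial Z$. By Lemma~\ref{lem:triangulate} and the second stage, after a common isotopy of the boundary they are equivalent to the duals of thin triangulations that agree on $\partial Z$. By the first stage $M\approx M'$, and by Corollary~\ref{cor:invariant} they are stably isotopic.

For existence, use Lemma~\ref{lem:triangulate} to write the coloring of $\partial Z$ as a dual coloring. Extend the triangulation over $Z$, and make it thin by Lemma~\ref{lem:extend}. The regions of the dual coloring are then good, so Corollary~\ref{cor:invariant} produces a multisection.
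\end{proof}

\section{Closed manifolds and bridge multisected links}\label{sec:links}

\subsection{Bridge multisections}

Let $X$ be a closed, connected, oriented $n$-manifold and let $S\subset X$ be a link. A \emph{trivial pair} of dimension $d\ge3$ is a connected orientable pair $(H,\mathcal D)$ built from balls and standard pairs $(D^d,D^{d-2})$ by attaching $1$-handles away from the disks.

\begin{definition}[Bridge multisection \cite{MZ18,CMRZ26}]
A \emph{bridge multisection} of $(X,S)$ is a $C$-coloring of $X$, modeled along $S$ on $(\R^k,\R^{k-2})\times\V^I$, such that $(X_I,S_I)$ is a trivial pair for $\emptyset\neq I\ne C$.
\end{definition}

The induced coloring of $S$ has $\dim S+1$ colors, and all its pieces are disjoint unions of balls. Such a coloring is called a \emph{gem}. It is encoded by the graph whose vertices are the points of $S_C$ and whose edges of color $i$ are the arcs of $S_{C-i}$.

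Suppose that two vertices $p,p'$ are joined by exactly the edges with colors in $P$, where $P$ and $Q=C-P$ are nonempty. They form a \emph{dipole} if no path with colors in $Q$ joins them, or equivalently if they lie in different components of $S_P$. The component $Y$ of $S_Q$ containing them is then $D^1\times D^P$, with its boundary colored from the second factor. \emph{Cancelling} the dipole is the overlay that recolors $Y\times D^Q$ from $D^P$. On the graph it deletes $p,p'$ and splices the loose edges of each color in $Q$. Ferri and Gagliardi proved that any two gems of a closed manifold are related by dipole moves up to isomorphism \cite{FG82}. We need to control the isotopy class.

\begin{lemma}[Dipole moves]\label{lem:dipole}
Any two gems of $S$ are related by dipole cancellations, their inverses, and isotopy.
\end{lemma}

\begin{proof}
Put $m=\dim S$. By \cite{FG82} we may assume that both gems are dual to $1$-thin triangulations, such as barycentric subdivisions. Allow one extra color and connect these by Lemma~\ref{lem:sweep}, with $\kappa=1$. Each intermediate triangulation maps nondegenerately to the boundary of the simplex on the $m+2$ colors.

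Following \cite[Sec.~3.3]{IKN17}, star a flag of faces of dimensions $m,m-1,\dots,1$ of this simplex, all containing the extra color. The result is the boundary $\Gamma$ of a cross-polytope, in which the facet $C$ is intact. Color $\Gamma$ properly by $C$, extending the colors of that facet, and pull back the subdivision and its colors. The two ends of the sequence are unchanged. Each flip now replaces a ball $\Delta$ in a triangulation $T$ by the complement of a copy of $\Delta$ in $\Gamma$. The ball $\Delta$ is shellable, being a stellar subdivision of a shellable ball.

Let $\Delta_k$ be the union of the first $k$ facets of a shelling. Form $T^k$ by removing the interior of $\Delta_k$ from both $T$ and $\Gamma$ and gluing along $\partial\Delta_k$. This need not be simplicial, but its dual is a gem. The two copies of the next facet share the ridges lying in $\Delta_k$, and they have different copies of its minimal new face. So they form a dipole, whose cancellation gives $T^{k+1}$. The last $T^k$ is the result of the replacement.

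Finally, $\Gamma$ is the double of a vertex star, which has a shelling that starts with $\Delta_1$. Cancelling the other doubled facets in reverse order carries $T^1$ to $T$. All these moves take place inside the ball $\Delta$, so the Alexander trick gives the statement up to isotopy.
\end{proof}

By Wall \cite{Wal67}, a locally flat submanifold of codimension two has a normal disk bundle with group $O(2)$, unique up to isotopy, also relative to the boundary. Given a bridge multisection with gem $\gamma$, build this bundle over the pieces of $S$ in order of increasing dimension, so that its coloring is pulled back from $\gamma$. Let $X^\circ$ be the exterior and $\pi\colon\partial X^\circ\to S$ the circle bundle. The pair $(X_I,S_I)$ is trivial exactly when $X^\circ_I$ is good. So \emph{bridge multisections with gem $\gamma$ correspond to multisections of $X^\circ$ extending $\pi^*\gamma$}.

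We now define a move that generalizes meridional stabilization of bridge splittings. Let $\gamma^-$ be obtained from $\gamma$ by cancelling a dipole. Let $\Theta$ be the coloring of $S\times[0,2]$ that is $\gamma^-$ over $[0,1]$ and $\gamma$ over $[1,2]$.

If $Q\subset I$, then $\Theta_I$ is $\gamma^-_I\times[0,2]$ together with one more component, a ball. If $Q\not\subset I$, then $\Theta_I$ collapses to $\gamma^-_I\times0$. To see this, first collapse the part over $[1,2]$ vertically. Then, if $I\cap Q\ne\emptyset$, collapse $Y_{I\cap P}\times D^Q_{I\cap Q}\times\{1\}$ onto its part over $\partial D^Q$. What remains is $\gamma_I^-\times[0,1]$.

Attach $\partial X^\circ\times[0,2]$, colored by $\pi^*\Theta$, to $X^\circ$ along level $2$. The preimage of a ball collapses to a circle, so the result is a multisection extending $\pi^*\gamma^-$. We say that the corresponding bridge multisection of $(X,S)$ is obtained by \emph{tubing}. In the central surface, disks around $p$ and $p'$ are replaced by an annulus.

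\begin{theorem}[Uniqueness of bridge multisections]\label{thm:bridge}
Every pair $(X,S)$ has a bridge multisection. Any two are related by isotopies of the pair, stabilizations, tubings, and their inverses. Two that induce the same gem on $S$ are stably isotopic.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:unique} to $X^\circ$. It shows that every gem of $S$ is induced by a bridge multisection, unique up to stable isotopy. Isotopies of $S$ extend to $X$, and each dipole cancellation is realized by a tubing. Now apply Lemma~\ref{lem:dipole}.
\end{proof}

\subsection{The algebraic correspondence}

Write
\[
G_{g,b}=\langle p_1,\dots,p_{2b},a_1,b_1,\dots,a_g,b_g\mid p_1\cdots p_{2b}=[a_1,b_1]\cdots[a_g,b_g]\rangle
\]
for the group of the oriented genus $g$ surface with $2b$ punctures, and $F_{g+b}=\langle t_1,\dots,t_b,h_1,\dots,h_g\rangle$. A \emph{bounding homomorphism} is a surjection $G_{g,b}\to F_{g+b}$ with two properties. The images of the $a_k$ and $b_k$ generate the quotient by the $t_j$, and the $p_k$ are sent, in some order, to conjugates of $t_1^{\pm1},\dots,t_b^{\pm1}$.

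We use the following result \cite[Lems.~2.3, 2.4 and Thm.~2.10]{BKKLR23}. Bounding homomorphisms, up to isomorphism of the target, correspond bijectively to trivial tangles in handlebodies bounded by the marked surface, up to homeomorphism rel boundary. The homomorphism is induced by inclusion into the tangle complement.

For tuples $\Phi=(\phi_i)_{i\in C}$ and $\Phi'=(\phi'_i)_{i\in C}$ of bounding homomorphisms we define four relations. The first two are those of \cite{BKKLR23}.

We write $\Phi\sim_h\Phi'$ if each $\phi'_i$ is $\phi_i$ followed by an automorphism of $F_{g+b}$.

We write $\Phi\sim_m\Phi'$ if $\phi_i'=\phi_i\circ\mu$ for all $i$, where $\mu$ is an automorphism of $G_{g,b}$ that permutes the conjugacy classes of the $p_k$ if $b>0$, and acts trivially on $H_2$ if $b=0$. By the Dehn--Nielsen--Baer theorem, these are the automorphisms induced by orientation-preserving homeomorphisms.

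We write $\Phi\sim_s\Phi'$ if the $\phi'_i$ are defined on $G_{g+1,b}$, agree with the $\phi_i$ on the old generators, and satisfy
\[
(\phi'_i(a_{g+1}),\phi'_i(b_{g+1}))=\begin{cases}(h_{g+1},1)&i\in P,\\ (1,h_{g+1})&i\in Q,\end{cases}
\]
for some partition $C=P\sqcup Q$ into nonempty sets.

For the last relation, join $p_k$ to $p_l$ by an edge of color $i$ when $\phi_i(p_l)$ is conjugate to $\phi_i(p_k)^{-1}$. Suppose that $p=p_{2b-1}$ and $p'=p_{2b}$ form a dipole in this graph, with partition $C=P\sqcup Q$. Setting $a_{g+1}=a$ and $b_{g+1}=p$ identifies
\[
G_{g+1,b-1}=\langle G_{g,b},\,a\mid p'=ap^{-1}a^{-1}\rangle .
\]
For $i\in P$, choose elements $w_i$ with $\phi_i(p')=w_i\phi_i(p)^{-1}w_i^{-1}$, all having the same image in the pushout of $(\phi_i)_{i\in P}$, and extend $\phi_i$ by $a\mapsto w_i$. For $i\in Q$, extend $\phi_i$ by $a\mapsto a$ to a map onto the free group
\[
\langle F_{g+b},\,a\mid \phi_i(p')=a\phi_i(p)^{-1}a^{-1}\rangle .
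\]
We write $\Phi\sim_t\Phi'$ if the $\phi_i'$ are these extensions, up to isomorphisms of their targets.

\begin{definition}[Admissible tuples]
We define a set $\Alg^{(n,n-2)}$ with an equivalence relation $\sim$, recursively in $n\ge3$. Its elements are the $(n-1)$-tuples of bounding homomorphisms on a common $G_{g,b}$ with the following property: for $2\le k\le n-2$, every subtuple of length $k$ lies in $\Alg^{(k+1,k-1)}$ and is equivalent there to some constant tuple $(\phi,\dots,\phi)$. The relation $\sim$ is generated by $\sim_h,\sim_m,\sim_s,\sim_t$ between elements of this set.
\end{definition}

Let $\Man^{(n,n-2)}$ be the set of closed, connected, oriented $n$-manifolds with a link, up to orientation-preserving homeomorphism of pairs. In a bridge multisection, the orientation of $X$ and the order of the colors orient $\Sigma$. After identifying $\Sigma$ with the standard marked surface, the tangles $(X_{C-i},S_{C-i})$ give a tuple, well defined up to $\sim_h$ and $\sim_m$. We say that the bridge multisection \emph{realizes} this tuple.

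\begin{lemma}[Uniqueness of fillings]\label{lem:fill}
Every homeomorphism between the boundaries of two trivial pairs of dimension $d\ge4$ extends over the pairs.
\end{lemma}

\begin{proof}
When there are no disks this is the theorem of Laudenbach--Po\'enaru \cite{LP72} for $d=4$ and of Cavicchioli--Hegenbarth \cite{CH93} for $d\ge5$; see \cite[Sec.~3]{BCGM23}. In general, isotope the homeomorphism to be a bundle map on $\partial\mathcal D\times D^2$. The obstruction to extending it over $\mathcal D\times D^2$ lies in $\pi_{d-3}(O(2))$ for each disk. This group vanishes for $d\ge5$. For $d=4$ the obstruction vanishes because the longitudes that are null-homotopic in the link complement are preserved. The homeomorphism is now defined on the boundary of the exterior of $\mathcal D$. That exterior is a $1$-handlebody, so the first case applies.
\end{proof}

\begin{theorem}\label{thm:main}
Let $n\ge3$. A tuple lies in $\Alg^{(n,n-2)}$ if and only if it is realized by a bridge multisection, which is then unique up to homeomorphism. Realization induces a bijection
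\[
\Alg^{(n,n-2)}/\!\sim\ \longrightarrow\ \Man^{(n,n-2)}.
\]
It restricts to a bijection from the tuples with $b=0$, modulo $\sim_h,\sim_m,\sim_s$, to the closed, connected, oriented $n$-manifolds.
\end{theorem}

\begin{proof}
We use induction on $n$.

\smallskip
\textbf{Claim 1.} \emph{The first sentence of the theorem holds.}

Let $J$ be a set of at least two colors and let $(H,\mathcal T)$ be the tangle given by $\phi$. The constant tuple indexed by $J$ is realized by $\partial((H,\mathcal T)\times D^J)$, colored from $D^J$. Every trivial pair of dimension $|J|+2$ is such a product, and it has an orientation-reversing symmetry. So by induction, a tuple of length less than $n-1$ is admissible and equivalent to a constant tuple exactly when it is realized by the boundary of a trivial pair.

In a bridge multisection, the subtuple indexed by $J\subsetneq C$ is realized by $\partial(X_{C-J},S_{C-J})$. So its tuple is admissible. Conversely, given an admissible tuple, start with the marked surface and the $n-1$ tangles, and attach the remaining pieces in order of increasing dimension, as in \cite[Thm.~3.2]{BCGM23}. When we come to $X_{C-J}$, its prospective boundary realizes the subtuple indexed by $J$, so it bounds a trivial pair. Collars in the pieces provide the local models. For uniqueness, extend the identity of the surface over the tangles, and then over the other pieces by Lemma~\ref{lem:fill}.

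\smallskip
\textbf{Claim 2.} \emph{Up to $\sim_h$ and $\sim_m$, stabilization corresponds to $\sim_s$ and tubing corresponds to $\sim_t$.}

The first statement follows from the description of the genus one multisections of $S^n$. For the second, note that the graph in the definition of $\sim_t$ is the graph of the gem. Tubing changes the punctured surface group by the displayed extension, with $a$ running once over the annulus.

For $i\in Q$, the exterior $X^\circ_{C-i}$ gains, besides collars, a solid torus glued along the two annuli around the strands at $p$ and $p'$. This gives the stated extension of $F_{g+b}$. For $i\in P$, the exterior $X^\circ_{C-i}$ gains only collars, so $a$ maps to some $w_i$ satisfying the stated equation. The same is true of $X^\circ_Q$, so all the $w_i$ have the same image in $\pi_1(X^\circ_Q)$. This group is the pushout of $(\phi_i)_{i\in P}$. That follows by induction from van Kampen's theorem, since a good piece of dimension at least four has the same fundamental group as its $\partial_+$.

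It remains to consider other choices of the $w_i$. Since $\phi_i(p)$ is primitive, it generates its centralizer, so any other choice has the form $w_i\phi_i(p)^{k_i}$. The meridian $p$ has infinite order in $\pi_1(X^\circ_Q)$, so all the $k_i$ equal one integer $k$. The two resulting tuples differ by the Dehn twist $a\mapsto ap^k$ and by isomorphisms of the targets.

\smallskip
The relations $\sim_h$ and $\sim_m$ do not change the realization. By Claim~2, realization therefore descends to the quotient. It is surjective by the existence part of Theorem~\ref{thm:bridge}, and injective by the uniqueness part together with Claim~2. Finally, $b=0$ exactly when the link is empty, and then no tubing occurs.
\end{proof}

\section{Examples and consequences}\label{sec:consequences}

For $n=4$, admissibility says that each pair represents an unlink in a connected sum of copies of $S^1\times S^2$, which is what the freeness conditions of \cite{BKKLR23} express. Our moves differ from the ones used there. We allow unbalanced stabilizations, we do not need to permute the colors, and tubing takes the place of all the perturbations.

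\begin{example}[Tubing the unknot]
Let $n=3$, $g=0$, $b=2$, and let $\phi_1,\phi_2$ send $(p_1,\dots,p_4)$ to
\[
(t_1,t_1^{-1},t_2,t_2^{-1})\qquad\text{and}\qquad(t_1,t_2,t_2^{-1},t_1^{-1}).
\]
This pair represents the unknot in $S^3$, and $p_3,p_4$ form a dipole with $P=\{1\}$. Take $w_1=1$. After renaming the generators of the targets as $t,h$, the tubed pair sends $(p_1,p_2,a_1,b_1)$ to
\[
(t,\ t^{-1},\ 1,\ h)\qquad\text{and}\qquad(t,\ h^{-1}t^{-1}h,\ h,\ h^{-1}th).
\]
This is a one-bridge splitting of the unknot of genus one.
\end{example}

\begin{corollary}
For $3\le n\le6$, the bijection of Theorem~\ref{thm:main} holds for smooth links in smooth manifolds, up to orientation-preserving diffeomorphism. In these dimensions, any two smooth multisections of a closed, connected, oriented manifold become diffeomorphic after stabilizations.
\end{corollary}

\begin{proof}
In dimensions at most six, smoothings of a PL manifold exist and are unique up to isotopy, also relative to the boundary, since $PL/O$ is $6$-connected; see \cite{HM74}. Apply this first to $S$ and then, using the normal bundle, to its exterior. This gives the first statement. For the second, Theorem~\ref{thm:unique} shows that the two diagrams agree after stabilizations. In these dimensions the diagram determines the smooth multisection \cite[Thm.~3.2]{BCGM23}.
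\end{proof}

The first statement fails for $n=7$, since every exotic $7$-sphere has a multisection of genus zero \cite[Rem.~3.3]{BCGM23} and so realizes the same tuple as $S^7$. This does not obstruct uniqueness within a fixed smooth manifold. However, the isotopies we construct are only PL, and we have not proved the smooth isotopy form of the question in \cite{BCGM23}.

\begin{question}
For $n\ge5$, do any two smooth multisections of a closed smooth $n$-manifold become smoothly isotopic after stabilizations?
\end{question}

\begin{thebibliography}{BKKLR23}

\bibitem[AGK18]{AGK18} A.~Abrams, D.~Gay, and R.~Kirby, Group trisections and smooth 4-manifolds, \emph{Geom. Topol.} 22 (2018), 1537--1545.

\bibitem[ABKNP26]{ABKNP26} R.~Aranda, S.~Blackwell, G.~Kim, P.~Naylor, and P.~Pongtanapaisan, Bridge position of 3-manifolds embedded in the 5-sphere, arXiv:2604.12182.

\bibitem[BHRT18]{BHRT18} M.~Bell, J.~Hass, J.~H. Rubinstein, and S.~Tillmann, Computing trisections of 4-manifolds, \emph{Proc. Natl. Acad. Sci. USA} 115 (2018); arXiv:1711.02763.

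\bibitem[BCGM23]{BCGM23} F.~Ben Aribi, S.~Courte, M.~Golla, and D.~Moussard, Multisections of higher-dimensional manifolds, arXiv:2303.08779.

\bibitem[BKKLR23]{BKKLR23} S.~Blackwell, R.~Kirby, M.~Klug, V.~Longo, and B.~Ruppik, A group-theoretic framework for low-dimensional topology, arXiv:2301.05685.

\bibitem[Cas95]{Cas95} M.~R. Casali, A note about bistellar operations on PL-manifolds with boundary, \emph{Geom. Dedicata} 56 (1995), 257--262.

\bibitem[CH93]{CH93} A.~Cavicchioli and F.~Hegenbarth, On the determination of PL manifolds by handles of lower dimension, \emph{Topology Appl.} 53 (1993).

\bibitem[CMRZ26]{CMRZ26} S.~Courte, D.~Moussard, Q.~Ren, and X.~Zhou, Multisections and bridge positions in arbitrary dimensions, arXiv:2608.00460.

\bibitem[Dis26]{Dis26} R.~Dissler, Relative multisections of higher-dimensional manifolds with boundary, arXiv:2608.22407.

\bibitem[FG82]{FG82} M.~Ferri and C.~Gagliardi, Crystallisation moves, \emph{Pacific J. Math.} 100 (1982), 85--103.

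\bibitem[GK16]{GK16} D.~Gay and R.~Kirby, Trisecting 4-manifolds, \emph{Geom. Topol.} 20 (2016), 3097--3132.

\bibitem[HM74]{HM74} M.~W. Hirsch and B.~Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann. of Math. Stud. 80, Princeton, 1974.

\bibitem[Hud69]{Hud69} J.~F.~P. Hudson, \emph{Piecewise linear topology}, Benjamin, 1969.

\bibitem[HKM20]{HKM20} M.~Hughes, S.~Kim, and M.~Miller, Isotopies of surfaces in 4-manifolds via banded unlink diagrams, \emph{Geom. Topol.} 24 (2020).

\bibitem[IKN17]{IKN17} I.~Izmestiev, S.~Klee, and I.~Novik, Simplicial moves on balanced complexes, \emph{Adv. Math.} 320 (2017); arXiv:1512.04384.

\bibitem[Jac69]{Jac69} W.~Jaco, Heegaard splittings and splitting homomorphisms, \emph{Trans. Amer. Math. Soc.} 144 (1969).

\bibitem[JTZ21]{JTZ21} A.~Juh\'asz, D.~Thurston, and I.~Zemke, Naturality and mapping class groups in Heegaard Floer homology, \emph{Mem. Amer. Math. Soc.} 273 (2021); arXiv:1210.4996.

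\bibitem[LP72]{LP72} F.~Laudenbach and V.~Po\'enaru, A note on 4-dimensional handlebodies, \emph{Bull. Soc. Math. France} 100 (1972).

\bibitem[MZ18]{MZ18} J.~Meier and A.~Zupan, Bridge trisections of knotted surfaces in 4-manifolds, \emph{Proc. Natl. Acad. Sci. USA} 115 (2018).

\bibitem[RS72]{RS72} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[RT20]{RT20} J.~H. Rubinstein and S.~Tillmann, Multisections of piecewise linear manifolds, \emph{Indiana Univ. Math. J.} 69 (2020); arXiv:1602.03279.

\bibitem[Sta66]{Sta66} J.~Stallings, How not to prove the Poincar\'e conjecture, in \emph{Topology Seminar, Wisconsin, 1965}, Ann. of Math. Stud. 60, Princeton, 1966.

\bibitem[Wal67]{Wal67} C.~T.~C. Wall, Locally flat PL submanifolds with codimension two, \emph{Proc. Cambridge Philos. Soc.} 63 (1967).

\end{thebibliography}

\end{document}
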